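\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\HH{\mathcal{H}}
\def\P{\mathcal{P}}
\def\S{\mathcal{S}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\ex{\textup{ex}}
\def\one{\mathbf{1}}

\begin{document}

\title{Phase transitions in the enumeration of $C_4$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s asked whether, to first order in the exponent, there are no more $C_4$-free graphs than subgraphs of one extremal graph. Yang recently showed that the answer is yes. We solve the finer problem in which each graph $G$ is given weight $\lambda^{e(G)}$: for every fixed $\lambda>0$ we determine the logarithm of the total weight asymptotically. The prediction of Erd\H{o}s is correct for $\lambda\ge1$, but it is false for $\lambda\le 0.9$, and the answer changes its form infinitely often as $\lambda\to0$. In each phase we find the typical structure, which is a partial $k$-fold cover of a graph that is asymptotically extremal and has few four-cycles.

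The main tool is a sharp upper bound on the matching polynomial of an arbitrary graph in terms of its degrees. It contains both Br\'egman's theorem on permanents and the bound of Davies, Jenssen, Perkins and Roberts for regular graphs.
\end{abstract}

\maketitle

\section{Introduction}

How many graphs on $n$ vertices avoid a given graph $H$, how many edges do they have, and what do they look like? When $H$ is not bipartite these questions have satisfying answers. When $H$ is bipartite and contains a cycle, it is hard even to find the asymptotics of the logarithm of their number. For $H=C_4$ this was achieved only very recently.

In this paper we treat $C_4$-free graphs with $\Theta(n^{3/2})$ edges, counted according to their number of edges. It turns out that the uniform distribution lies just inside the first of an infinite sequence of phases. In all the other phases, the subgraphs of extremal graphs form an exponentially small minority.

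\subsection{History and background}

Write $\ex(n,H)$ for the largest number of edges of an $H$-free graph on $n$ vertices. Taking subgraphs of an extremal graph gives $2^{\ex(n,H)}$ $H$-free graphs. This is sharp up to a factor $1+o(1)$ in the exponent when $H$ is a clique, by Erd\H{o}s, Kleitman and Rothschild~\cite{EKR}, and more generally when $H$ is not bipartite, by Erd\H{o}s, Frankl and R\"odl~\cite{EFR}. The statement that it is sharp whenever $H$ contains a cycle is usually attributed to Erd\H{o}s.

For the four-cycle it is classical~\cite{Brown,ERS,KST} that
\begin{equation}\label{eq:ex}
\ex(n,C_4)=\big(\tfrac12+o(1)\big)n^{3/2}.
\end{equation}
Kleitman and Winston~\cite{KW} bounded the number of $C_4$-free graphs by $2^{O(n^{3/2})}$. Balogh and Samotij~\cite{BS} showed that almost all of them have at most $(1-c)\ex(n,C_4)$ edges, in support of a conjecture of Balogh, Bollob\'as and Simonovits~\cite{BBS}.

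Morris and Saxton~\cite{MS} extended the theorem of Kleitman and Winston to all even cycles, using hypergraph containers~\cite{BMS,ST}. They also refuted the prediction of Erd\H{o}s for $C_6$, by blowing up the vertices of a dense graph and replacing its edges by matchings. They noted that this construction narrowly fails for $C_4$. Yang~\cite{Y1} has now proved that there are $2^{(1+o(1))\ex(n,C_4)}$ $C_4$-free graphs on $n$ vertices. See~\cite{Y2} for an extension of his upper bound to complete bipartite graphs.

\subsection{Main results}

For $\lambda>0$ let
$$W_n(\lambda)=\sum_G\lambda^{e(G)},$$
where the sum runs over the $C_4$-free graphs on $[n]$. Let $G_{n,\lambda}$ be the random $C_4$-free graph that equals $G$ with probability $\lambda^{e(G)}/W_n(\lambda)$. This is $G(n,p)$ conditioned to be $C_4$-free, where $\lambda=p/(1-p)$. Logarithms are natural. Set
\begin{equation}\label{eq:def}
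z_k(\lambda)=\sum_{j=0}^k\binom kj^2j!\,\lambda^j,\qquad f_k(\lambda)=\frac{\log z_k(\lambda)}{2k^{3/2}},\qquad f(\lambda)=\max_{k\ge1}f_k(\lambda).
\end{equation}
Thus $z_k$ counts the matchings of $K_{k,k}$ by size.

\begin{thm}\label{thm:main}
For every fixed $\lambda>0$,
$$\log W_n(\lambda)=\big(f(\lambda)+o(1)\big)n^{3/2}.$$
\end{thm}

The subgraphs of an extremal graph account for the term $k=1$, and the case $\lambda=1$ is Yang's theorem. Call $\lambda$ \emph{regular} if the maximum in~\eqref{eq:def} is attained by a single integer, and denote this integer by $k(\lambda)$.

\begin{prop}\label{prop:phases}
Each compact subset of $(0,\infty)$ contains only finitely many points that are not regular, and $k(\lambda)\to\infty$ as $\lambda\to0$. Every $\lambda\ge1$ is regular with $k(\lambda)=1$, whereas $f(\lambda)>f_1(\lambda)$ for $0<\lambda\le0.9$.
\end{prop}

So there are infinitely many phases. The next theorem shows that they differ in structure. A \emph{partial $k$-cover} of a graph $B$ is a graph on $[n]$ formed by choosing disjoint $k$-sets $V_b\subset[n]$ for $b\in V(B)$, and placing a matching (of any size) between $V_b$ and $V_{b'}$ for each $bb'\in E(B)$.

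\begin{thm}\label{thm:structure}
Let $\lambda$ be regular, let $k=k(\lambda)$ and let $\eps>0$. With high probability the following hold.
\begin{itemize}
\item[$(a)$] $\big|e(G_{n,\lambda})-\lambda f_k'(\lambda)n^{3/2}\big|\le\eps n^{3/2}$.
\item[$(b)$] Deleting at most $\eps n^{3/2}$ edges turns $G_{n,\lambda}$ into a partial $k$-cover of a graph $B$ with at most $n/k$ vertices, at least $(\frac12-\eps)(n/k)^{3/2}$ edges, and at most $\eps n^2$ four-cycles.
\end{itemize}
\end{thm}

In particular, almost every $C_4$-free graph has $(\frac12+o(1))\ex(n,C_4)$ edges. We can also count graphs with a prescribed number of edges.

\begin{cor}\label{cor:m}
Let $\lambda$ be regular, let $c=\lambda f'_{k(\lambda)}(\lambda)$, and let $m=(c+o(1))n^{3/2}$. The number of $C_4$-free graphs on $[n]$ with exactly $m$ edges is
$$\exp\Big(\big(f(\lambda)-c\log\lambda+o(1)\big)n^{3/2}\Big).$$
\end{cor}

This covers every $c\in[\frac14,\frac12)$, where the answer is $\binom{\ex(n,C_4)}{m}e^{o(n^{3/2})}$, and infinitely many further intervals of densities, which accumulate at zero.

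Let us say where these results stop. For densities between two consecutive phases we obtain only the upper bound $\inf_\lambda\lambda^{-m}W_n(\lambda)$. We also prove nothing about longer cycles. In particular, we do not settle the conjecture of Morris and Saxton that the prediction of Erd\H{o}s fails for every even cycle of length at least six.

\subsection{A sharp inequality for matchings}

For a finite simple graph $F$, let $Z_F(\lambda)=\sum_M\lambda^{|M|}$, the sum being over all matchings $M$ of $F$. Our main technical result is the following.

\begin{thm}\label{thm:matchings}
For every graph $F$ and every $\lambda\ge0$,
$$Z_F(\lambda)\le\prod_{x\in V(F)}z_{d(x)}(\lambda)^{1/(2d(x))},$$
where an isolated vertex contributes the factor $1$.
\end{thm}

Equality holds for disjoint unions of balanced complete bipartite graphs, of any sizes. Letting $\lambda\to\infty$ gives Br\'egman's theorem~\cite{Bregman} and its extension to non-bipartite graphs, due to Kahn and Lov\'asz (see~\cite{AF}). For regular $F$, the inequality was proved by Davies, Jenssen, Perkins and Roberts~\cite{DJPR}, by linear programming. For irregular graphs, Ilinca and Kahn~\cite{IK} gave bounds that are asymptotically sharp as the degrees grow, and Yang~\cite{Y1} proved that $\log_2Z_F(1)\le\frac12\sum_x\sqrt{d(x)}$. Theorem~\ref{thm:main} requires a bound that is exact for every $K_{k,k}$ and is valid for irregular graphs, so none of these results suffices.

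Section~\ref{sec:prelim} contains an outline and the lower bounds. We prove Theorem~\ref{thm:matchings} in Section~\ref{sec:match} and construct containers in Section~\ref{sec:cont}. The counting results are proved in Section~\ref{sec:count}, and Theorem~\ref{thm:structure} in Section~\ref{sec:struct}.

\section{Preliminaries}\label{sec:prelim}

\subsection{An outline of the proof}

We first show that each $C_4$-free graph is, apart from $o(n^{3/2})$ edges, a matching in one of a small number of auxiliary graphs $F^*$, and that each of these satisfies $\sum_x\sqrt{d(x)}\le(1+o(1))n^{3/2}$. This reduction is due to Yang~\cite{Y1}. We include a proof, since we need a version that keeps track of edges and allows a stability analysis. Theorem~\ref{thm:matchings} then gives
$$\log Z_{F^*}(\lambda)\le\sum_xf_{d(x)}(\lambda)\sqrt{d(x)}\le\big(f(\lambda)+o(1)\big)n^{3/2}.$$
Theorem~\ref{thm:structure} comes from examining when these inequalities are nearly tight.

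\subsection{Lower bounds}\label{sec:lower}

We use the construction of Morris and Saxton~\cite{MS}, who adapted an idea of Saxton and Thomason for Sidon sets. Fix $k$, and let $B$ be an extremal $C_4$-free graph on $\lfloor n/k\rfloor$ vertices. A four-cycle in a partial $k$-cover of $B$ would project to a closed non-backtracking walk of length four in $B$, which is a four-cycle. So all partial $k$-covers of $B$ are $C_4$-free. Fixing the sets $V_b$ and using~\eqref{eq:ex}, we obtain
\begin{equation}\label{eq:lower}
W_n(\lambda)\ge z_k(\lambda)^{e(B)}=\exp\big((f_k(\lambda)+o(1))n^{3/2}\big).
\end{equation}

\subsection{Three simple facts}

Counting matchings with a marked edge gives
\begin{equation}\label{eq:deriv}
Z_F'=\sum_{xy\in E(F)}Z_{F-x-y},\qquad\text{and in particular}\qquad z_d'=d^2z_{d-1},
\end{equation}
where $z_0=1$. Considering the partners of the vertices on one side of $K_{d,d}$ gives
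\begin{equation}\label{eq:crude}
(1+d\lambda)z_{d-1}\le z_d\le(1+d\lambda)^d.
\end{equation}
Finally, if $G$ is $C_4$-free and $A,S\subset V(G)$, then $\sum_{v\in A}\binom{|N_G(v)\cap S|}2\le\binom{|S|}2$. By the Cauchy--Schwarz inequality, it follows that
\begin{equation}\label{eq:KST}
\sum_{v\in A}|N_G(v)\cap S|\le|A|+|S|\sqrt{|A|}.
\end{equation}

\section{The matching inequality}\label{sec:match}

As in Schrijver's proof~\cite{Sch} of Br\'egman's theorem, we use induction and delete both ends of an edge. As in~\cite{DJPR}, we compare derivatives with respect to $\lambda$. The induction step needs precise information on how $z_d$ depends on $d$, so we begin with that.

\subsection{Complete bipartite graphs}

Fix $\lambda>0$, and let $R_d=z_d/z_{d-1}$ for $d\ge1$.

\begin{lemma}\label{lem:ratio}
The sequence $(R_d)_{d\ge1}$ is concave, and $(R_d/d)_{d\ge1}$ is log-convex.
\end{lemma}

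\begin{proof}
Let $L_d(x)=\sum_j\binom djx^j/j!$, so that $z_d(\lambda)=d!\,\lambda^dL_d(1/\lambda)$. Put $y_d=L_d/L_{d-1}-1$. Then
\begin{equation}\label{eq:R}
R_d=\lambda d\,\big(1+y_d(1/\lambda)\big).
\end{equation}
We have $y_d(x)>0$ for $x>0$, and $y_d(x)=x+O(x^2)$ as $x\to0$. Comparing coefficients shows that $xL_d'=d(L_d-L_{d-1})$ and $L_d'-L_{d-1}'=L_{d-1}$. Hence $L_{d-1}'/L_{d-1}=dy_d/x-1$, and
$$y_d'=1-y_d\frac{L_{d-1}'}{L_{d-1}}=1+y_d-\frac{d\,y_d^2}{x}.$$
Therefore the functions $t_d=dy_d$ and $v_d=1/y_d$ satisfy
$$t_d'=d+t_d-\frac{t_d^2}{x}\qquad\text{and}\qquad v_d'=\frac dx-v_d-v_d^2.$$
We claim that, for each $x>0$, both $t_d(x)$ and $v_d(x)$ are concave in $d$. We use the inequality $a^2-2b^2+c^2\ge2b(a-2b+c)$.

Let $d\ge2$ and $w=t_{d-1}-2t_d+t_{d+1}$. Then $w'\le(1-2t_d/x)w$, so
$$w(x)\exp\Big(-\int_1^x\big(1-2t_d(s)/s\big)\,ds\Big)$$
is non-increasing. It tends to zero as $x\to0$, since $w\to0$ and the integrand is bounded. Thus $w\le0$.

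Now let $w=v_{d-1}-2v_d+v_{d+1}$. Then $w'\le-(1+2v_d)w$, so
$$w(x)\exp\Big(\int_1^x\big(1+2v_d(s)\big)\,ds\Big)$$
is non-increasing. Since $v_i(x)=1/x+O(1)$ for each $i$, as $x\to0$ the function $w$ stays bounded and the integral tends to $-\infty$. Again $w\le0$, and the claim is proved.

By~\eqref{eq:R}, the sequence $R_d=\lambda(d+t_d)$ is concave. A positive concave sequence is log-concave, so $y_d=1/v_d$ is log-convex. A sum of log-convex sequences is log-convex, so $R_d/d=\lambda(1+y_d)$ is log-convex.
\end{proof}

Set $b_0=0$ and $b_d=(\log z_d)/(2d)$ for $d\ge1$. Define
$$r_d=b_d-b_{d-1}\quad\text{for }d\ge2,\qquad\text{and}\qquad r_1=r_2.$$
Since $z_2=1+4\lambda+2\lambda^2\le(1+\lambda)^4$, we have $b_2\le2b_1$. Hence
\begin{equation}\label{eq:drop}
b_d-b_{d-1}\ge r_d\qquad\text{for every }d\ge1.
\end{equation}

\begin{lemma}\label{lem:r}
For every $d\ge1$ we have $0\le r_d-r_{d+1}\le\dfrac1{2d(d+1)}$.
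\end{lemma}

\begin{proof}
The case $d=1$ is trivial. For $i\ge2$, let $\kappa_i=\log\big(R_i^2/(R_{i-1}R_{i+1})\big)$. By Lemma~\ref{lem:ratio},
$$0\le\kappa_i\le\log\frac{i^2}{i^2-1}\le\frac1{i(i-1)}.$$
Let $\Delta_i=2b_i-b_{i-1}-b_{i+1}$. Substituting $\log R_i=2ib_i-2(i-1)b_{i-1}$ gives
$$\kappa_i=2(i+1)\Delta_i-2(i-2)\Delta_{i-1}.$$
After multiplication by $i(i-1)$ the right-hand side telescopes, so for $d\ge2$,
$$2(d+1)d(d-1)\Delta_d=\sum_{i=2}^di(i-1)\kappa_i\in[0,d-1].$$
As $\Delta_d=r_d-r_{d+1}$ for $d\ge2$, the lemma follows.
\end{proof}

The next lemma supplies the weights for an application of the AM--GM inequality.

\begin{lemma}\label{lem:theta}
There are positive numbers $\theta_1,\theta_2,\ldots$ such that, for all $d,j\ge1$,
$$\theta_j/\theta_d\le1+2d(r_j-r_d).$$
\end{lemma}

\begin{proof}
Let $\theta_1=1$ and $\theta_{i+1}=\theta_i-2i\theta_i(r_i-r_{i+1})$. By Lemma~\ref{lem:r} and induction, $\theta_{i+1}\ge\theta_i\cdot i/(i+1)>0$, so $i\theta_i$ is non-decreasing. If $j<d$, then
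$$\theta_j-\theta_d=\sum_{i=j}^{d-1}2i\theta_i(r_i-r_{i+1})\le2d\theta_d(r_j-r_d).$$
If $j>d$, then
$$\theta_d-\theta_j=\sum_{i=d}^{j-1}2i\theta_i(r_i-r_{i+1})\ge2d\theta_d(r_d-r_j).\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:matchings}}

Let $U_F=\exp\sum_xb_{d(x)}$ be the claimed bound. We show that $Z_F(\lambda)\le U_F(\lambda)$ for all $\lambda\ge0$, by induction on the number of vertices. The empty graph is trivial, and we may assume that $F$ has no isolated vertices. Both functions equal $1$ at $\lambda=0$. By~\eqref{eq:deriv} and the induction hypothesis, it is therefore enough to prove that
\begin{equation}\label{eq:goal}
\sum_{xy\in E(F)}U_{F-x-y}(\lambda)\le U_F'(\lambda)\qquad\text{for every }\lambda>0.
\end{equation}

Fix $\lambda$. For a vertex $x$, write $b_x$, $r_x$ and $\theta_x$ for $b_{d(x)}$, $r_{d(x)}$ and $\theta_{d(x)}$, and define
$$s_x=\exp\big(-b_x-(d(x)-1)r_x\big),\qquad h_x=\sum_{w\in N(x)}(r_w-r_x).$$
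Then $s_x^2=z_{d(x)-1}/z_{d(x)}$, also when $d(x)=1$. So~\eqref{eq:deriv} gives
\begin{equation}\label{eq:logder}
\frac{U_F'}{U_F}=\frac12\sum_xd(x)s_x^2.
\end{equation}

Consider the effect on $\log U_F$ of deleting the ends of an edge $xy$. The terms $b_x$ and $b_y$ disappear. If another vertex $w$ is adjacent to exactly one of $x$ and $y$, then its term drops by at least $r_w$, by~\eqref{eq:drop}. If it is adjacent to both, then its term drops by at least $r_{d(w)}+r_{d(w)-1}\ge2r_w$, by Lemma~\ref{lem:r}. Hence
$$\frac{U_{F-x-y}}{U_F}\le\exp\Big(-b_x-b_y-\sum_{w\in N(x)\setminus\{y\}}r_w-\sum_{w\in N(y)\setminus\{x\}}r_w\Big)=s_xe^{-h_x}\cdot s_ye^{-h_y}.$$
By the AM--GM inequality, this is at most
$$\frac12\Big(s_x^2e^{-2h_x}\,\frac{\theta_y}{\theta_x}+s_y^2e^{-2h_y}\,\frac{\theta_x}{\theta_y}\Big).$$
Lemma~\ref{lem:theta} gives $\sum_{y\in N(x)}\theta_y/\theta_x\le d(x)(1+2h_x)$. Summing over the edges, we obtain
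$$\sum_{xy\in E(F)}\frac{U_{F-x-y}}{U_F}\le\frac12\sum_xd(x)s_x^2\,(1+2h_x)e^{-2h_x}\le\frac12\sum_xd(x)s_x^2.$$
Together with~\eqref{eq:logder}, this proves~\eqref{eq:goal}.\qed

\subsection{Proof of Proposition~\ref{prop:phases}}

By~\eqref{eq:crude}, $f_k\to0$ uniformly on compact sets as $k\to\infty$. So on a compact subset of $(0,\infty)$ only finitely many $k$ attain the maximum in~\eqref{eq:def}. The functions $f_k$ are analytic, and they are distinct because $f_k'(0)=\sqrt k/2$. Hence only finitely many points of the set are not regular. The formula for $f_k'(0)$ also shows that $f_{k+1}>f_k$ near zero, so $k(\lambda)\to\infty$ as $\lambda\to0$.

Next, we show that $z_k(1)<2^{k^{3/2}}$ for all $k\ge2$. This holds for $z_2(1)=7$, $z_3(1)=34$ and $z_4(1)=209$. For $k\ge5$ and $\lambda=1$, Lemma~\ref{lem:ratio} gives
$$R_k\le R_4+(k-4)(R_4-R_3)\le1.3k+1\le2(k-1)\le2^{\frac32\sqrt{k-1}}\le2^{k^{3/2}-(k-1)^{3/2}},$$
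and the claim follows by induction. Thus $f_k(1)<f_1(1)$ for $k\ge2$. For $\lambda\ge1$, by~\eqref{eq:deriv} and~\eqref{eq:crude},
$$\frac{z_k'}{z_k}\le\frac{k^2}{1+k\lambda}\le\frac{k^{3/2}}{1+\lambda}.$$
So $f_k-f_1$ is non-increasing on $[1,\infty)$, and is negative there.

Finally, let $\phi(\lambda)=\log z_2(\lambda)-2^{3/2}\log(1+\lambda)$. Its derivative has the sign of $4(1+\lambda)^2-2^{3/2}(1+4\lambda+2\lambda^2)$, which is positive at zero and decreasing. Since $\phi(0)=0$ and $\phi(0.9)>1.827-1.816>0$, we have $f_2>f_1$ on $(0,0.9]$.\qed

\section{Hypergraph containers}\label{sec:cont}

We use two known results. The first is the case $\ell=2$ of~\cite[Theorem~1.2]{MS}.

\begin{thm}\label{thm:MS}
For every $\delta>0$ there is a constant $C$ such that, for all large $n$, some family of at most $2^{\delta n^{3/2}}$ graphs on $[n]$, each with at most $Cn^{3/2}$ edges, contains a supergraph of every $C_4$-free graph on $[n]$.
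\end{thm}

The second is the container theorem of~\cite{BMS,ST}. The following form is implied by~\cite[Theorem~4.2]{MS}. Here $\Delta_j(\HH)$ is the largest number of edges of $\HH$ that contain a given $j$-set.

\begin{thm}\label{thm:cont}
There is a constant $\gamma>0$ with the following property. Let $\HH$ be a non-empty $4$-uniform hypergraph on $N$ vertices, let $0<\tau<1/2$, and suppose that
$$\frac N{e(\HH)}\sum_{j=2}^4\frac{\Delta_j(\HH)}{\tau^{j-1}}\le\gamma.$$
Then there are at most $\exp\big(\tau\log(1/\tau)N/\gamma\big)$ vertex sets, each spanning at most $(1-\gamma)e(\HH)$ edges, such that every independent set lies in one of them.
\end{thm}

The rest of this section follows the method of Yang~\cite{Y1}. Fix $\delta>0$ and the corresponding constant $C$. Set $L=\log n$ and $t=\lfloor\log L\rfloor$. Terms $o(\cdot)$ may depend on $C$ and $\lambda$, but not on the graphs under consideration. Given a graph $D$ on $[n]$, call a four-cycle \emph{light} if neither of its diagonals is an edge of $D$.

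\begin{defn}
A \emph{template} is a pair $(F,D)$ of graphs on $[n]$ such that $e(F)\le Cn^{3/2}$, $\Delta(D)\le L^7$, and $F$ has at most $n^2/L$ light four-cycles.
\end{defn}

For each template and each $v\in[n]$, we fix a partition of $N_F(v)$ into \emph{cells at $v$}. First remove $t$-sets that are connected in $D$, one at a time, for as long as possible. These are the \emph{large} cells. The components of $D$ on the remaining vertices are the \emph{small} cells, and each has fewer than $t$ vertices. Note that no edge of $D$ joins two different small cells at $v$.

The \emph{split graph} $F^*$ has a vertex $(v,S)$ for each $v\in[n]$ and each cell $S$ at $v$. We also refer to these vertices as cells. Each edge $uv$ of $F$ gives an edge of $F^*$, which joins the cell at $v$ containing $u$ to the cell at $u$ containing $v$. So $F^*$ is a simple graph, and $(v,S)$ has degree $|S|$. We identify $E(F^*)$ with $E(F)$.

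\begin{prop}\label{prop:templates}
There is a family of at most $\exp\big((\delta+o(1))n^{3/2}\big)$ triples $(X,F,D)$, where $(F,D)$ is a template and $X$ is a graph with $o(n^{3/2})$ edges, such that every $C_4$-free graph on $[n]$ is the edge-disjoint union of $X$ and a matching of $F^*$ for one of these triples.
\end{prop}

\begin{proof}
Let $G$ be $C_4$-free, and let $F_0\supset G$ be given by Theorem~\ref{thm:MS}. We delete edges from $F_0$ and from $G$, and let $X$ consist of the edges deleted from $G$.

\smallskip
\emph{Step 1: degrees.} At most $2Cn/L$ vertices have degree greater than $L\sqrt n$ in $F_0$. Delete all edges that meet them. By~\eqref{eq:KST} with $A=[n]$, the graph $G$ loses $O(n^{3/2}/L)$ edges.

\smallskip
\emph{Step 2: codegrees.} Call a pair of vertices \emph{heavy} if it has at least $\sqrt n/L^5$ common neighbours in what remains of $F_0$. Suppose that a vertex $a$ forms a heavy pair with each member of a set $S$ of size $\lceil L^7\rceil$. Then delete all edges between $S$ and the current neighbourhood $A$ of $a$. Repeat this while possible, making the choices by a fixed rule.

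Each round removes at least $L^2\sqrt n/2$ edges of $F_0$, so there are at most $2Cn/L^2$ rounds. By~\eqref{eq:KST}, each round removes at most $2L\sqrt n$ edges of $G$. So $G$ loses $O(n^{3/2}/L)$ edges. Let $F_1$ be what remains of $F_0$, and let $D$ be the graph of its heavy pairs. Both are determined by $F_0$, and $\Delta(D)\le L^7$.

\smallskip
\emph{Step 3: light cycles.} Let $F\subset F_1$, and let $\HH$ be the hypergraph on $E(F)$ whose edges are the light four-cycles of $F$. Two edges $ua$ and $ub$ lie in a common light cycle only if $ab\notin E(D)$. Two disjoint edges lie in at most two four-cycles, and three edges lie in at most one. Hence $\Delta_2(\HH)\le\sqrt n/L^5+2$ and $\Delta_3(\HH),\Delta_4(\HH)\le1$. If $e(\HH)>n^2/L$ and $\tau=L^{-3}$, then
$$\frac{e(F)}{e(\HH)}\sum_{j=2}^4\frac{\Delta_j(\HH)}{\tau^{j-1}}\le\frac{CL}{\sqrt n}\Big(\frac{\sqrt n}{L^2}+O(L^9)\Big)=o(1),$$
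so Theorem~\ref{thm:cont} applies. Start from $F_1$ and apply the theorem repeatedly, with $D$ fixed, until every container has at most $n^2/L$ light cycles. This takes $O(L)$ rounds. It produces at most $\exp\big(O(n^{3/2}L^{-2}\log L)\big)$ templates $(F,D)$, and for one of them $G\cap F_1\subset F$.

\smallskip
\emph{Step 4: cells.} Two vertices that share a cell are at distance less than $t$ in $D$. There are at most $n(L^7+1)^t=n^{1+o(1)}$ such pairs. Each has at most one common neighbour in $G$. By deleting one edge of $G$ for each pair, we ensure that each $v$ has at most one neighbour in each cell at $v$. The remaining edges of $G$ then form a matching of $F^*$.

\smallskip
Finally, $X$ is a set of $o(n^{3/2})$ edges of $F_0$, and $e(F_0)\le Cn^{3/2}$. So given $F_0$ there are $\exp\big(o(n^{3/2})\big)$ choices for $X$.
\end{proof}

\section{Counting $C_4$-free graphs}\label{sec:count}

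The following lemma refines the Cauchy--Schwarz argument of~\cite{Y1}.

\begin{lemma}\label{lem:CS}
Let $(F,D)$ be a template. For each $v\in[n]$, let $\S_v$ be a set of small cells at $v$, and let $g_v=\sum_{S\in\S_v}|S|^{-1/2}\one_S\in\mathbb R^n$. Let $\omega(v,w)$ be the maximum of $|S\cap S'|/\sqrt{|S||S'|}$ over $S\in\S_v$ and $S'\in\S_w$, or zero if there is no such pair. Then
$$\Big\|\sum_vg_v\Big\|^2\le\sum_{v\ne w}\omega(v,w)+o(n^2),$$
where the sum is over ordered pairs.
\end{lemma}

\begin{proof}
We have $0\le g_v\le\one_{N_F(v)}$. So the terms $\langle g_v,g_w\rangle$ with $v=w$ or $vw\in E(D)$ sum to at most $2(L^7+1)e(F)=o(n^2)$.

Consider any other pair with $\langle g_v,g_w\rangle>0$. Choose $S\in\S_v$, $S'\in\S_w$ and $x\in S\cap S'$. The coordinates in $S\cap S'$ contribute at most $\omega(v,w)$ to the inner product. Any other coordinate $y$ contributes at most $1$. If it contributes at all, then $x$ and $y$ lie in different small cells at $v$ or at $w$, so $xy\notin E(D)$ and the cycle $vxwy$ is light. Each light cycle arises for at most four ordered pairs $(v,w)$, so these coordinates contribute at most $4n^2/L$ in total.
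\end{proof}

Apply the lemma with all small cells. Since $\omega\le1$, the sum of $\sqrt{|S|}$ over the small cells is
$$\Big\langle\one_{[n]},\sum_vg_v\Big\rangle\le\sqrt n\,\Big\|\sum_vg_v\Big\|\le(1+o(1))n^{3/2}.$$
The corresponding sum over the large cells is at most $2e(F)/\sqrt t=o(n^{3/2})$. Therefore every template satisfies
\begin{equation}\label{eq:capacity}
\sum_{(v,S)\in V(F^*)}\sqrt{|S|}\le(1+o(1))n^{3/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is~\eqref{eq:lower}. For the upper bound, Theorem~\ref{thm:matchings} and~\eqref{eq:capacity} show that every template satisfies
\begin{equation}\label{eq:template}
\log Z_{F^*}(\lambda)\le\sum_{(v,S)\in V(F^*)}f_{|S|}(\lambda)\sqrt{|S|}\le\big(f(\lambda)+o(1)\big)n^{3/2}.
\end{equation}
Hence, by Proposition~\ref{prop:templates},
$$W_n(\lambda)\le\sum_{(X,F,D)}\lambda^{e(X)}Z_{F^*}(\lambda)\le\exp\big((f(\lambda)+\delta+o(1))n^{3/2}\big).$$
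Since $\delta>0$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:m}]
The number of graphs is at most $\lambda^{-m}W_n(\lambda)$, which gives the upper bound. For the lower bound, let $k=k(\lambda)$, let $B$ be as in Section~\ref{sec:lower}, and let $N=e(B)$. Put $a_j=\binom kj^2j!$ and $\pi_j=a_j\lambda^j/z_k(\lambda)$. Then $N\sum_jj\pi_j=(c+o(1))n^{3/2}$. Since $\pi_0,\pi_1>0$, we can choose non-negative integers $N_j=\pi_jN+o(N)$ with $\sum_jN_j=N$ and $\sum_jjN_j=m$. By Stirling's formula, the number of partial $k$-covers of $B$ in which exactly $N_j$ of the matchings have size $j$, for each $j$, is at least
$$N!\prod_{j=0}^k\frac{a_j^{N_j}}{N_j!}=z_k(\lambda)^N\lambda^{-m}e^{o(N)}.\qedhere$$
\end{proof}

\section{The typical structure}\label{sec:struct}

Fix a regular $\lambda$. Write $k=k(\lambda)$, $f=f(\lambda)$ and $f_j=f_j(\lambda)$. In this section the constants implicit in $O(\cdot)$ depend only on $\lambda$, and in particular not on $C$.

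Given a template, call two disjoint $k$-sets $S$ and $S'$ \emph{linked} if $S$ is a cell at every vertex of $S'$, and $S'$ is a cell at every vertex of $S$. These $2k$ cells then form a component $K_{k,k}$ of $F^*$.

\begin{lemma}\label{lem:stab}
Let $0<\eta<1$ and let $n$ be large. Suppose that $(F,D)$ is a template with $\log Z_{F^*}(\lambda)\ge(f-\eta)n^{3/2}$. Then there is a family $\P$ of disjoint $k$-sets such that all but $O(\sqrt\eta)n^{3/2}$ cells belong to the components formed by linked pairs of members of $\P$. The number of these linked pairs is at least $\big(\frac12-O(\sqrt\eta)\big)(n/k)^{3/2}$.
\end{lemma}

\begin{proof}
We first find the size of the cells. Since $\lambda$ is regular and $f_j\to0$, we have $\sup_{j\ne k}f_j<f$. For a $k$-set $S$, let $N(S)$ be the number of vertices at which $S$ is a cell. By~\eqref{eq:capacity} and~\eqref{eq:template},
\begin{equation}\label{eq:sizes}
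\sum_{(v,S):\,|S|\ne k}\sqrt{|S|}=O(\eta)n^{3/2}\qquad\text{and}\qquad\sqrt k\sum_SN(S)=\big(1+O(\eta)\big)n^{3/2}.
\end{equation}

Next we find $\P$. For $u\in[n]$, let $m(u)=\sum_{S\ni u}N(S)$ and $M(u)=\max_{S\ni u}N(S)$. By~\eqref{eq:sizes} and the Cauchy--Schwarz inequality, $\sum_um(u)^2\ge(1-O(\eta))kn^2$.

Apply Lemma~\ref{lem:CS} to the cells of size $k$, which are small because $k<t$. The vector $\sum_vg_v$ is $m/\sqrt k$. Moreover, $\omega(v,w)\le1-1/k$ unless some $k$-set is a cell at both $v$ and $w$. Therefore
$$\frac1k\sum_um(u)^2\le\Big(1-\frac1k\Big)n^2+\frac1k\min\Big\{n^2,\sum_SN(S)^2\Big\}+o(n^2).$$
It follows that $\sum_um(u)^2\le(1+o(1))kn^2$, and that $\sum_SN(S)^2\ge(1-O(\eta))n^2$. Since $\sum_um(u)M(u)\ge k\sum_SN(S)^2$, we obtain
$$\sum_u\big(m(u)-M(u)\big)^2\le\sum_um(u)\big(m(u)-M(u)\big)=O(\eta)n^2.$$
Hence $\sum_u\big(m(u)-M(u)\big)=O(\sqrt\eta)n^{3/2}$.

Let $\P$ consist of the $k$-sets $S$ such that $N(S)>m(u)/2$ for every $u\in S$. These sets are disjoint. For each $u$, the sum of $N(S)$ over the sets $S\ni u$ with $N(S)\le m(u)/2$ is at most $2(m(u)-M(u))$; to see this, consider the cases $M(u)>m(u)/2$ and $M(u)\le m(u)/2$. Thus $\sum_{S\notin\P}N(S)=O(\sqrt\eta)n^{3/2}$. Call a cell $(v,S)$ \emph{typical} if $S\in\P$. By~\eqref{eq:sizes},
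\begin{equation}\label{eq:atypical}
\sum_{(v,S)\text{ not typical}}\sqrt{|S|}=O(\sqrt\eta)n^{3/2},
\end{equation}
and there are $(1+O(\sqrt\eta))n^{3/2}/\sqrt k$ typical cells.

Finally, we find the linked pairs. Let $F^\circ$ be the subgraph of $F^*$ induced by the typical cells. A matching of $F^*$ consists of a matching of $F^\circ$ and at most one edge at each of the other cells. So, by~\eqref{eq:atypical},
$$Z_{F^*}(\lambda)\le Z_{F^\circ}(\lambda)\prod_{(v,S)\text{ not typical}}(1+\lambda|S|)\le Z_{F^\circ}(\lambda)\exp\big(O(\sqrt\eta)n^{3/2}\big).$$
Applying Theorem~\ref{thm:matchings} to $F^\circ$, we deduce that
$$f\sum_{x\in V(F^\circ)}\sqrt{d_{F^\circ}(x)}\ge\big(f-O(\sqrt\eta)\big)n^{3/2}.$$
All degrees in $F^\circ$ are at most $k$. Comparing with the number of typical cells, we see that only $O(\sqrt\eta)n^{3/2}$ of them have degree less than $k$.

If a typical cell $(v,S)$ has a typical neighbour $(u,S')$, then $u\in S$ and $v\in S'$. As the members of $\P$ are disjoint, the component of $F^\circ$ containing these two cells lies within
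$$\{(v',S):v'\in S'\}\cup\{(u',S'):u'\in S\}.$$
So every component has at most $2k$ vertices. If all its degrees equal $k$, then it comes from a linked pair. Thus all but $O(\sqrt\eta)n^{3/2}$ cells lie in such components. Each of them has $2k$ cells, which gives the bound on the number of linked pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
We have $f=f_k$ in a neighbourhood of $\lambda$. Let $c=\lambda f_k'(\lambda)$. For every $s>0$, Markov's inequality gives
$$\mathbb P\big(e(G_{n,\lambda})\ge(c+\eps)n^{3/2}\big)\le\frac{W_n(\lambda e^s)}{W_n(\lambda)}\,e^{-s(c+\eps)n^{3/2}}.$$
By Theorem~\ref{thm:main}, this tends to zero if $s$ is a sufficiently small constant. The lower tail is treated in the same way, and $(a)$ follows.

For $(b)$, let $\eta$ be small in terms of $\eps$ and $\lambda$, and apply Proposition~\ref{prop:templates} with $\delta=\eta/2$. The graphs that arise from triples with $\log Z_{F^*}(\lambda)<(f-\eta)n^{3/2}$ have total weight at most $\exp\big((f-\eta/2+o(1))n^{3/2}\big)$, which is $o(W_n(\lambda))$. So with high probability $G_{n,\lambda}$ is the union of $X$ and a matching $M$ of $F^*$, for a template that satisfies the hypothesis of Lemma~\ref{lem:stab}.

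Let $B$ be the graph on $\P$ whose edges are the linked pairs. It has at most $n/k$ vertices and at least $(\frac12-\eps)(n/k)^{3/2}$ edges. Only $O(\sqrt\eta)n^{3/2}$ edges of $M$ lie outside the components that correspond to edges of $B$, since each such edge covers one of the exceptional cells. Deleting these edges and $X$ leaves a partial $k$-cover of $B$.

It remains to count the four-cycles of $B$. Given such a cycle $S_1S_2S_3S_4$, choose $u_i\in S_i$. Then $u_1u_2u_3u_4$ is a cycle of $F$. The vertices $u_1$ and $u_3$ lie in different small cells at $u_2$, so $u_1u_3\notin E(D)$, and likewise $u_2u_4\notin E(D)$. Hence this cycle is light. Different cycles of $B$ give different cycles of $F$, so $B$ has at most $n^2/L\le\eps n^2$ four-cycles.
\end{proof}

\end{document}
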